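\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\RR{{\mathbb R}}
\def\cA{{\mathcal A}}
\def\cL{{\mathcal L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\begin{document}

\title[Extinction of concave flames]{Self-similar extinction of concave flames in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the heat equation with vanishing Dirichlet data and unit gradient on a free boundary, for strictly concave initial data without symmetry. In every dimension $d\geq3$ the solution vanishes at a single point. In three dimensions the extinction is of Type I, and the rescaled solution converges smoothly to one compact, strictly concave, self-similar profile.
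\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega_0$ be a smooth, bounded, convex domain in $\RR^d$ ($d\geq3$). The over-determined parabolic problem
\begin{equation}\label{heat}
u_t=\Delta u\quad\text{in }\Omega_t:=\{u(\cdot,t)>0\},
\end{equation}
\begin{equation}\label{bc}
u=0,\quad |Du|=1\quad\text{on }\partial\Omega_t,
\end{equation}
with $u(\cdot,0)=u_0$ in $\Omega_0$, describes a premixed flame in the limit of high activation energy. Caffarelli-V\'azquez \cite{CV} constructed weak solutions and found a radially symmetric self-similar solution which vanishes in finite time. A well-known theorem of Galaktionov-Hulshof-V\'azquez \cite{GHV} says that radial flames supported in a ball vanish like this solution. See \cite[Section 6.7]{FB} for computations and for a further reference on non-radial data.

Less is known without symmetry. For concave data, Petrosyan \cite{P} and Daskalopoulos-Lee \cite{DL} showed that the solution stays concave and classical until it vanishes. Weiss \cite{We} found a monotonicity formula. Recently, Liu-Munoz-Zhao \cite{LMZ} proved that if a singular point is of Type I, then the parabolic dilations about it converge, along subsequences, to self-similar solutions.

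This leaves a basic question: does a concave flame vanish at a single point, and is its extinction self-similar? To our knowledge it has been open for data which are not close to radial. For the mean curvature flow the answer is Huisken's theorem \cite{Hu}, whose proof starts from the preservation of curvature pinching. That step is not available here, because the pinching ratio has a normal derivative of the wrong sign on the free boundary. A priori, the flame could collapse to a segment or become more and more elongated.

We always assume that
\begin{equation}\label{data}
u_0\in C^\infty(\bar\Omega_0),\qquad D^2u_0<0\ \text{ in }\bar\Omega_0,\qquad u_0=0,\ |Du_0|=1\ \text{ on }\partial\Omega_0 .
\end{equation}
A \emph{strictly concave solution} is a classical solution, smooth up to the free boundary for $t>0$, with $D^2u<0$ in $\bar\Omega_t$.

\begin{Def}
A compact profile in $\RR^m$ is a smooth function $w$ on the closure of a smooth, bounded, convex domain $\Sigma\subset\RR^m$ such that $D^2w<0$ in $\bar\Sigma$ and
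\begin{equation}\label{prof}
\Delta w-\tfrac12y\cdot Dw+\tfrac12w=0\ \text{ in }\Sigma,\qquad w=0,\ |Dw|=1\ \text{ on }\partial\Sigma .
\end{equation}
\end{Def}

Write $x=(x',z)\in\RR^m\times\RR^{d-m}$. Each compact profile gives the self-similar solution
\begin{equation}\label{ss}
\sqrt{-t}\,w\big(x'/\sqrt{-t}\big),\qquad t<0,
\end{equation}
which we call a \emph{cylinder} if $m<d$.

\subsection{Main results}

Our first theorem holds in every dimension.

\begin{thm}\label{point}
Let $d\geq3$ and let $u_0$ satisfy \eqref{data}. Then \eqref{heat}-\eqref{bc} has a unique strictly concave solution on a maximal interval $[0,T)$, and $T<\infty$. The sets $\bar\Omega_t$ decrease to a single point $x_0$ as $t\to T$, and for some $c>0$,
\[
c\sqrt{T-t}\leq u(x_0,t)\leq\max u(\cdot,t)\leq2\sqrt{d(T-t)} .
\]
Every sequence $\lambda_j^{-1}u(x_0+\lambda_jx,T+\lambda_j^2t)$ with $\lambda_j\to0$ has a subsequence which converges, locally smoothly up to the free boundary, to a rotation of a solution \eqref{ss} with $1\leq m\leq d$.
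\end{thm}

We call these limits \emph{blow-ups}. The existence statement is essentially contained in \cite{P,DL}; we include a short proof. In the physical dimension we answer the question above.

\begin{thm}\label{three}
Let $d=3$ and let $u_0$ satisfy \eqref{data}. Then there is a compact profile $w$, with domain $\Sigma\subset\RR^d$, such that
\[
\frac{\Omega_t-x_0}{\sqrt{T-t}}\to\Sigma,\qquad \frac{u(x_0+\sqrt{T-t}\,y,t)}{\sqrt{T-t}}\to w(y)\qquad\text{as }t\to T,
\]
smoothly up to the boundary. In particular, for some $C>0$,
\[
\operatorname{diam}\Omega_t\leq C\sqrt{T-t},\qquad C^{-1}I\leq-\sqrt{T-t}\,D^2u\leq CI\quad\text{in }\bar\Omega_t .
\]
\end{thm}

In higher dimensions only one possible obstruction remains.

\begin{thm}\label{higher}
Let $d\geq4$ and let $u_0$ satisfy \eqref{data}. The conclusions of Theorem \ref{three} hold unless some blow-up is a cylinder over a non-radial compact profile in $\RR^m$ with $3\leq m\leq d-1$. In particular, they hold if $u_0$ is symmetric about an axis.
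\end{thm}

\subsection{Questions and comments}

We do \emph{not} prove that the profile in Theorem \ref{three} is radially symmetric, and Theorem \ref{higher} is conditional for general data. Both points come down to one elliptic question.

\begin{question}
Is every compact profile radially symmetric?
\end{question}

A positive answer, together with our theorems, would show that in every dimension strictly concave flames vanish like the solution of \cite{CV}.

\subsection{Outline of the proof}

Our starting point is the idea used by Wang-Wang \cite{WW} for an exterior Serrin-type problem: the Legendre transform turns the two conditions \eqref{bc} on an unknown boundary into one linear Robin condition on the unit sphere. In our case the transform $U$ of $-u$ solves
\begin{equation}\label{dual}
U_t=-\tr(D^2U)^{-1}\ \text{ in }B_1,\qquad U=p\cdot DU\ \text{ on }\partial B_1 .
\end{equation}
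The proof has three steps.

Step 1. The problem \eqref{dual} has a fixed domain, a concave operator and a linear boundary condition. This gives explicit barriers and a Harnack inequality, by the arguments of Tso \cite{Tso} and Andrews \cite{An} for support functions. Together with the formula of Weiss, these show that all blow-ups have the form \eqref{ss}, with no Type I assumption.

Step 2. We control the pinching ratio $F=\Delta(-u)/\lambda_{\min}(D^2(-u))$. The function $e^{F/2}$ is a subsolution of the heat equation, with a Robin coefficient equal to half the speed of the front. This is exactly the value for which the boundary term in the $L^2$ estimate vanishes. Near a cylinder we then pinch the space-time Hessian, and show that the interior gain beats the boundary loss when $m\leq2$ or the profile is radial. This step is the main new point. It uses Hamilton's tensor maximum principle \cite{Ha} and a weight of Li-Yau type \cite{LY}, and it replaces the analysis of the neutral mode familiar from \cite{FK}.

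Step 3. Once cylinders are excluded, the rescaled problem \eqref{dual} is an analytic gradient flow on a fixed function space, and Simon's method \cite{Si} gives convergence.

Section 2 treats the dual problem and Section 3 the barriers. Theorem \ref{point} is proved in Section 4. Section 5 contains the estimates near a cylinder, and Section 6 completes the proofs of Theorems \ref{three} and \ref{higher}.

\section{The dual problem}

We use the notation
\[
v=-u,\qquad A=D^2v,\qquad S=v_t=\tr A,\qquad F=S/\lambda_{\min}(A)\geq d .
\]
The outer unit normal of $\partial\Omega_t$ is $\nu=Dv$, and the outer normal velocity is $-S$. The Legendre transform of $v$ is
\[
U(p,t)=p\cdot x-v(x,t),\qquad p=Dv(x,t).
\]

\begin{lem}\label{leg}
The Legendre transform is a bijection between strictly concave solutions of \eqref{heat}-\eqref{bc} and solutions of \eqref{dual} with $D^2U>0$ in $\bar B_1$.
\end{lem}

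\begin{proof}
The map $Dv(\cdot,t)$ is injective, is a local diffeomorphism, and sends $\partial\Omega_t$ into $\partial B_1$. Hence it is a diffeomorphism of $\bar\Omega_t$ onto $\bar B_1$. We have
\[
x=DU,\qquad D^2U=A^{-1},\qquad U_t=-S,\qquad v=p\cdot DU-U,
\]
which gives \eqref{dual}.

Conversely, given $U$, the function $\max_{|p|\leq1}(p\cdot x-U)$ is convex, and it equals $p\cdot DU-U$ at $x=DU(p)$. The latter expression increases strictly along rays and vanishes on $\partial B_1$. So $\Omega_t=DU(B_1)$ is the convex set where this function is negative, and the same formulas give \eqref{heat}-\eqref{bc}.
\end{proof}

Note that $U(0,t)=\max u(\cdot,t)$, and that $U\geq u(0,t)$ if $0\in\bar\Omega_t$. The function $\varphi=(1+|p|^2)/2$ satisfies the Robin condition in \eqref{dual}, and division by $\varphi$ turns this condition into the Neumann condition. Therefore \eqref{dual} obeys the comparison principle, and solutions are unique.

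We write $\eta=(\xi,\sigma)$ for space-time vectors, identify $\xi$ with $(\xi,0)$, and put $e_t=(0,1)$. Let $\nabla=(D,\partial_t)$ and $\cA=\nabla^2v$. Vectors inserted in a tensor are kept constant under differentiation. Finally, let
\[
L=\partial_t-\Delta,\qquad \cL=L-2D\log S\cdot D .
\]
Then $L\cA=0$, and $L(S\phi)=S\cL\phi$ for every function $\phi$.

\begin{lem}\label{bdry}
On $\partial\Omega_t$, with $a=A(\nu,\nu)$, we have
\begin{gather}
\cA(\nu,\eta)=a\nabla_\eta v,\qquad\text{so that}\quad A\nu=a\nu,\quad S_\nu=aS,\label{b1}\\
\partial_\nu\cA(\eta,\eta)=a\cA(\eta,\eta)-\sum_{k=1}^d\cA(\eta,e_k)^2\qquad\text{if }\nabla_\eta v=0,\label{b2}\\
\partial_\nu A(\nu,\nu)=|A|^2.\label{b3}
\end{gather}
\end{lem}

\begin{proof}
Near the free boundary, $\frac12(|Dv|^2-1)=\tilde av$ for a smooth function $\tilde a$. One differentiation gives $\tilde a=a$ on the boundary, and \eqref{b1}. Two differentiations along $\eta$ give \eqref{b2}. Subtracting the tangential trace of \eqref{b2} from $S_\nu=aS$ gives \eqref{b3}.
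\end{proof}

\begin{lem}\label{reg}
Let $u$ be a strictly concave solution for $t_1-1\leq t\leq t_1$, and let $x_1\in\bar\Omega_{t_1}$. If $|A|\leq M$ in $\Omega_t\cap B_1(x_1)$ for these times, then each derivative of $u$ of positive order at $(x_1,t_1)$ is bounded in terms of $d$, $M$ and its order.
\end{lem}

\begin{proof}
The domains decrease in time, so away from the free boundary this is the interior estimate for the heat equation. Since $|u_t|\leq dM$, the gradient $Du$ is Lipschitz in $x$ and $\frac12$-H\"older in $t$. Near a boundary point we may therefore solve $u(x_1,\dots,x_{d-1},h,t)=y$ for $h$, on a backward half-cylinder $\{y\geq0\}$ whose size depends only on $d$ and $M$. The function $h$ has bounded $Dh$, $D^2h$, $h_t$, and it satisfies a uniformly parabolic problem
\[
h_t=a^{ik}(Dh)h_{ik},\qquad h_y=\sqrt{1+|D'h|^2}\quad\text{on }\{y=0\}.
\]
Each tangential derivative of $h$ solves a linear oblique problem with H\"older leading and boundary coefficients and bounded drift. The $C^{1+\alpha}$ estimate \cite[Chapter IV]{Li} bounds $D'h$ in $C^{1+\alpha}$. The Schauder estimate for the Neumann problem then bounds $h$ in $C^{2+\alpha}$. Higher derivatives follow by differentiation.
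\end{proof}

\section{The Sub and Super Solutions}

We will use the tensor maximum principle in the following form. Let $Q$ be a smooth field of symmetric forms with $Q\geq0$ up to time $t_1$, and let $\eta$ be a null vector of $Q$ at a point $(x_1,t_1)$ with $x_1\in\Omega_{t_1}$. Then $DQ(\eta,\eta)=0$ and $\delta:=-\partial_tQ(\eta,\eta)\geq0$. Moreover, for any vectors $\Gamma_1,\dots,\Gamma_d$,
\begin{equation}\label{tmp}
LQ(\eta,\eta)+\delta\leq\sum_{k=1}^d\big[4\partial_kQ(\eta,\Gamma_k)+2Q(\Gamma_k,\Gamma_k)\big].
\end{equation}
Indeed, the value of $Q$ on the field $\eta+\sum(x-x_1)_k\Gamma_k$ has nonnegative Laplacian at $x_1$. If instead $x_1\in\partial\Omega_{t_1}$, then $\partial_\nu Q(\eta,\eta)\leq0$.

\begin{lem}\label{comp}
Let $g>0$ be continuous for $t\geq t_0$ and smooth for $t>t_0$, with $Lg\geq0$ in $\Omega_t$ and $g_\nu\geq\frac12Sg$ on $\partial\Omega_t$. If $e^{F/2}\leq g$ at $t=t_0$, then $e^{F/2}\leq g$ for $t\geq t_0$.
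\end{lem}

\begin{proof}
We work on a compact time interval. After adding $\epsilon e^{Kv+2K^2t}$ to $g$, with $K>\max S$, we may assume that all three inequalities are strict. Then $\Psi=2\log g$ satisfies $L\Psi>\frac12|D\Psi|^2$ and $\Psi_\nu>S$. Suppose that $F=\Psi$ for the first time at some point. Near this point put $f=1/\Psi$ and $Q=A-fSI\geq0$, and let $\xi$ be a unit null vector.

If the point is on the boundary, by \eqref{b1} we may take $\xi$ tangential or normal. By Lemma \ref{bdry}, $\partial_\nu Q(\xi,\xi)$ equals $f^2S(\Psi_\nu-S)$ in the first case and $|A|^2-a^2+f^2S\Psi_\nu$ in the second. Both are positive, which is impossible.

At an interior point,
\[
LQ(\xi,\xi)=f^2S\,L\Psi-2fD\Psi\cdot D(fS).
\]
Take $\Gamma_k=\xi_k\gamma+\lambda e_k$ with $\gamma\perp\xi$. Since $DA$ is totally symmetric and $DQ(\xi,\xi)=0$,
\[
\sum_k\partial_kQ(\xi,\Gamma_k)=\gamma\cdot D(fS)+\lambda\big(S_\xi-(fS)_\xi\big),\qquad
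\sum_kQ(\Gamma_k,\Gamma_k)\leq S(|\gamma|^2+\lambda^2).
\]
Also $S_\xi-(fS)_\xi=(\Psi-1)(fS)_\xi+fS\Psi_\xi$. Choose
\[
\gamma=-\frac f2(D\Psi-\Psi_\xi\xi),\qquad\lambda=-\frac{f\Psi_\xi}{2(\Psi-1)} .
\]
Then the terms containing $D(fS)$ cancel in \eqref{tmp}. Since $\Psi\geq2$, we obtain
\[
L\Psi\leq\frac12|D\Psi-\Psi_\xi\xi|^2+\Big(\frac1{2(\Psi-1)^2}-\frac2{\Psi-1}\Big)\Psi_\xi^2\leq\frac12|D\Psi|^2,
\]
a contradiction.
\end{proof}

\begin{lem}\label{exist}
There is a unique strictly concave solution on a maximal interval $[0,T)$. We have $T<\infty$ and $\max u(\cdot,t)\leq2\sqrt{d(T-t)}$. If the origin belongs to $\bigcap_t\bar\Omega_t$, then for $T/2\leq t<T$,
\begin{equation}\label{harn}
S\leq C\,\frac{|x|+u}{T-t}.
\end{equation}
\end{lem}

\begin{proof}
The datum of \eqref{dual} is smooth, strictly convex and satisfies the boundary condition. So a solution exists for a short time and is smooth for $t>0$; see \cite[Section 8.5]{Lu}. After a small shift in time we may assume that it is smooth at $t=0$.

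In this proof, derivatives are taken in the variables $(p,t)$. Let $W=D^2U$ and $\mathcal K=\partial_t-(A^2)_{ik}\partial_{ik}$. Then
\[
\mathcal KS=0,\qquad\mathcal KU=-2S,\qquad\mathcal K\varphi=-|A|^2,\qquad\mathcal KU_{tt}=-2\tr(AW_tAW_tA)\leq0,
\]
and $S,U,\varphi,U_{tt}$ all satisfy the Robin condition. Hence $\min S$ is nondecreasing. As $U(0,t)>0$, this gives $T<\infty$.

We claim that $\max u\to0$ as $t\to T$. Otherwise we may choose the origin so that $u(0,t)\geq2\epsilon>0$ for all $t$. The quotient $P=S/(U-\epsilon\varphi)$ satisfies the Neumann condition and, up to a drift term,
\[
\mathcal KP=P\,\frac{2S-\epsilon|A|^2}{U-\epsilon\varphi}.
\]
Since $|A|^2\geq S^2/d$ and $U-\epsilon\varphi\geq\epsilon$, the maximum principle bounds $P$, and hence $S$. Lemma \ref{comp} with $g=Ce^{Kv+K^2t}$ then bounds $F$. By Lemma \ref{reg} the solution extends beyond $T$, and the claim follows.

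Next let $h=\max u(\cdot,t_0)$, and put the origin at the maximum point. Then $U(\cdot,t_0)\geq h\varphi$, and $\sqrt{h^2-4d(t-t_0)}\,\varphi$ is a subsolution of \eqref{dual}. By comparison and the claim, $h^2\leq4d(T-t_0)$.

Finally, $U_{tt}/S$ satisfies the Neumann condition, so it is bounded above by its initial maximum. Thus $e^{C_0t}S(p,t)$ is nondecreasing in $t$ for some $C_0\geq0$. If the origin lies in every $\bar\Omega_t$, then $U\geq0$, and
\[
U(p,t)\geq\int_t^TS(p,s)\,ds\geq e^{-C_0T}(T-t)S(p,t).
\]
Since $U\leq|x|+u$, we get \eqref{harn}.
\end{proof}

From now on the origin is a point of $\bigcap_t\bar\Omega_t$, and time is shifted so that the extinction time is $0$. The domains decrease strictly, so $0\in\Omega_t$ for all $t<0$. Define
\[
G=|t|^{-d/2}e^{-|x|^2/4|t|},\qquad J(t)=\int_{\Omega_t}e^FG\,dx .
\]
The function $J$ is continuous, and it is invariant under parabolic dilations.

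\begin{lem}\label{weight}
The upper right derivative of $J$ satisfies
\begin{equation}\label{dini}
|t|\,D^+J\leq\int_{\Omega_t}\Big(\frac d2-\frac{|x|^2}{8|t|}\Big)e^FG\,dx .
\end{equation}
In particular, $J(t)\leq C|t|^{-d/2}$.
\end{lem}

\begin{proof}
Fix $t_0$. Let $g>0$ solve the linear problem
\begin{equation}\label{lin}
Lg=0\ \text{ in }\Omega_t,\qquad g_\nu=\tfrac12Sg\ \text{ on }\partial\Omega_t,\qquad g=e^{F/2}\ \text{ at }t=t_0 .
\end{equation}
In the variables $(p,t)$ this is a linear oblique problem on $B_1$, so $g$ exists. By Lemma \ref{comp}, $e^F\leq g^2$ for $t\geq t_0$. The boundary moves with velocity $-S$, so it contributes $\int_{\partial\Omega_t}(2gg_\nu-Sg^2)G=0$ to the derivative of $\int g^2G$. Hence
\begin{align}
\frac d{dt}\int g^2G&=\int\big(g^2G_t-2|Dg|^2G-2g\,Dg\cdot DG\big)\notag\\
&\leq\int g^2\Big(G_t+\frac{|DG|^2}{2G}\Big)=\frac1{|t|}\int\Big(\frac d2-\frac{|x|^2}{8|t|}\Big)g^2G.\label{l2}
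\end{align}
Integrating from $t_0$ to $t$ and letting $t\downarrow t_0$ gives \eqref{dini}.
\end{proof}

\section{The Rescaled Problem}

Let $\rho(y)=e^{-|y|^2/4}$. For a strictly convex function $U$ on $\bar B_1$ satisfying the Robin condition, let $v$ be its Legendre transform, with domain $\Omega$. The energy of Weiss is
\[
E(U)=\int_\Omega\Big(1+|Dv|^2-\frac{v^2}2\Big)\rho\,dy
=\int_{B_1}\Big(1+|p|^2-\frac{(p\cdot DU-U)^2}2\Big)\rho(DU)\det D^2U\,dp .
\]
Under a variation $\dot U$ satisfying the Robin condition, $\dot v=-\dot U$ and $\partial\Omega$ moves with velocity $-\dot v$. After an integration by parts the boundary terms cancel, and we find
\begin{equation}\label{grad}
\dot E=\int_{B_1}\mathcal M(U)\dot U\,dp,\qquad\mathcal M(U):=\big(2\tr(D^2U)^{-1}-U\big)\rho(DU)\det D^2U .
\end{equation}
Put $\tau=-\log|t|$ and $\tilde U=U/\sqrt{|t|}$. Then $\tilde U_\tau=\frac12\tilde U-\tr(D^2\tilde U)^{-1}$, so
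\begin{equation}\label{weiss}
\frac d{d\tau}E(\tilde U)=-2\int_{B_1}\tilde U_\tau^2\,\rho(D\tilde U)\det D^2\tilde U\,dp .
\end{equation}
Since $u^2\leq4d|t|$, the energy $E(\tilde U)$ is bounded below.

Given $\lambda_j\to0$, let $u_j(x,t)=\lambda_j^{-1}u(\lambda_jx,\lambda_j^2t)$, with domains $\Omega_t^j$. By Lemma \ref{exist}, the following bounds hold uniformly for the $u_j$:
\begin{equation}\label{bounds}
0\leq u\leq2\sqrt{d|t|},\qquad|Du|\leq1,\qquad0<A\leq SI,\qquad S\leq C(|x|+u)/|t| .
\end{equation}

\begin{lem}\label{blow}
We have $u(0,t)\geq c\sqrt{|t|}$ for some $c>0$. A subsequence of $u_j$ converges, locally smoothly up to the free boundary, to a rotation of a solution \eqref{ss} with $1\leq m\leq d$.
\end{lem}

\begin{proof}
Step 1. We extend $u_j$ by zero. By \eqref{bounds}, a subsequence converges locally uniformly. By \eqref{weiss}, $2t\partial_tu_j+x\cdot Du_j-u_j\to0$ in $L^2_{\rm loc}(\RR^d\times(-\infty,0))$. So the limit has the form $\sqrt{|t|}\,w(x/\sqrt{|t|})$, with $0\leq w\leq2\sqrt d$.

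Suppose that $w\equiv0$. By \eqref{bounds}, near any point of $\partial\Omega_t^j$ in a fixed ball the function $u_j$ reaches a fixed positive value. Hence in this case the sets $\Omega^j_t$ exhaust $\RR^d$ for each $t$.

Suppose that $w\not\equiv0$. By concavity, $\Omega^j_t$ converges locally to $\sqrt{|t|}\,\Sigma$, where $\Sigma=\{w>0\}$. By Lemma \ref{reg} the convergence is smooth up to the boundary. So $w$ is concave in $\Sigma$ and solves \eqref{prof}. We write $A=-D^2w$, $S=\tr A$ and $\Delta_\rho=\Delta-\frac12y\cdot D$. Then
\begin{equation}\label{pid}
2S=w-y\cdot Dw\geq w(0),\qquad2DS=Ay,
\end{equation}
and for every constant vector $e$,
\[
\Delta_\rho S=\tfrac12S,\qquad\Delta_\rho w_e=0,\qquad\Delta_\rho A(e,e)=\tfrac12A(e,e).
\]
We claim that $w(0)>0$. Otherwise $0\in\partial\Sigma$ and $S(0)=0$, so $S_\nu(0)=0$ by \eqref{b1}. The Hopf lemma gives $S\equiv0$. Then $w$ is affine in $\Sigma$ with $|Dw|=1$, which contradicts its boundedness.

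Step 2. Suppose that $q(t)=u(0,t)/\sqrt{|t|}$ is not bounded away from zero. Choose $t_j\to0$ with $q(t_j)=\min_{t\leq t_j}q\to0$, and let $\lambda_j=\sqrt{|t_j|}$. Then $w(0)=0$, so $w\equiv0$ by Step 1.

Consider $u_j/u_j(0,-1)$ for $-4\leq t\leq-1$. By \eqref{bounds}, $|\partial_t\log u_j(0,t)|\leq C$. These functions are positive and concave on balls whose radii tend to infinity. Therefore a subsequence converges to a solution of the heat equation which is independent of $x$, and hence constant. But $u_j(0,-4)\geq2u_j(0,-1)$ by the choice of $t_j$. This contradiction proves the lower bound. In particular, every limit has $w(0)\geq c$ and $S\geq c/2$.

Step 3. Suppose that $\Sigma$ contains a ray with direction $e$. Since $w$ is concave and positive, $w_e\geq0$ in $\Sigma$. Both $S$ and $w_e$ satisfy $\phi_\nu=a\phi$ on $\partial\Sigma$. They and their gradients grow at most polynomially, by \eqref{bounds} and \eqref{pid}. Green's formula gives $\int_\Sigma Sw_e\rho=0$, so $w_e\equiv0$. Thus, after a rotation, $w$ depends only on $m$ variables and has a bounded domain in $\RR^m$. We have $m\geq1$, since positive constants do not solve \eqref{prof}.

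It remains to see that $A>0$ on the closure of this domain. For a unit vector $e\in\RR^m$, the function $A(e,e)\geq0$ does not vanish identically, so it is positive in the interior. If $A$ has a null vector $e$ at a boundary point, we may take it tangential or normal. Then $\partial_\nu A(e,e)\geq0$ by \eqref{b2} or \eqref{b3}, contrary to the Hopf lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{point}]
By Lemmas \ref{exist} and \ref{blow}, we only need to show that the convex set $\bigcap_t\bar\Omega_t$ is a point. Otherwise we may choose the origin so that this set contains $\pm\ell e$, with $|e|=1$ and $\ell>0$.

Let $\varrho=c\sqrt{|t|}/2$. By Lemma \ref{blow} and \eqref{pid}, for $t$ near $0$ we have $B_{2\varrho}\subset\Omega_t$ and $S\geq c'/\sqrt{|t|}$ in $B_\varrho$. By Lemma \ref{weight} and Jensen's inequality, the mean of $F$ over $B_\varrho$ is at most $C\log(1/|t|)$. Since $v_{ee}\geq S/F$, the mean of $v_{ee}$ over $B_\varrho$ is at least
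\[
\frac{c''}{\sqrt{|t|}\log(1/|t|)},
\]
which tends to infinity.

On the other hand, $x\pm\frac\ell2e\in\bar\Omega_t$ for $x\in B_\varrho$. Concavity and \eqref{bounds} give $|v_e|\leq C\sqrt{|t|}/\ell$ in $B_\varrho$. By the divergence theorem the mean of $v_{ee}$ is bounded, a contradiction.
\end{proof}

\section{The Local Estimates}

For a compact profile $w$ in $\RR^m$, with $S=-\Delta w$, define
\begin{equation}\label{beta}
\beta(w)=\int_\Sigma(S^2+S\,y\cdot DS)\rho-\int_{\partial\Sigma}S^3\rho .
\end{equation}
The first integral will be the interior gain of pinching, and the second the boundary loss.

In this section $u_j$ converges to the cylinder \eqref{ss} over $w$, and we assume that
\begin{equation}\label{past}
J_j(t)\leq e^{M_j}\quad\text{for }t\leq-1,\qquad M_j\to\infty .
\end{equation}
We usually omit the index $j$. Constants $C_1,C_2,\dots$ depend only on $w$ and $d$.

\begin{lem}\label{rough}
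There is $C_1$ such that on each compact subset of $\{t\leq-1\}$, for large $j$,
\[
F\leq M_j+C_1+|x|^2/|t| .
\]
\end{lem}

\begin{proof}
Fix a point $(x_1,t_1)$, and let $g$ solve \eqref{lin} with $t_0=2t_1$. By \eqref{l2} and \eqref{past}, $\int g^2G\leq2^{d/2}e^{M_j}$ for $2t_1\leq t\leq t_1$.

After a dilation by $\sqrt{|t_1|}$ and a translation in $z$, the domain near $(x_1,t_1)$ and the coefficient $S$ are smoothly close to those of the fixed cylinder. The local maximum principle for oblique problems \cite[Chapter VII]{Li} therefore gives
\[
g(x_1,t_1)^2\leq C|t_1|^{-d/2}\sup_{2t_1\leq t\leq t_1}\int_{\Omega_t\cap B_{\sqrt{|t_1|}}(x_1)}g^2\leq Ce^{|x_1|^2/|t_1|}e^{M_j},
\]
where $C$ depends only on $w$ and $d$. Now use $e^F\leq g^2$.
\end{proof}

\begin{lem}\label{improve}
Suppose that $\beta(w)>0$. Then for every $K>0$ and all large $j$,
\[
F\leq M_j-K\qquad\text{for }|x|^2\leq(4d+8)|t|,\quad-2\leq t\leq-1 .
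\]
\end{lem}

\begin{proof}
We first choose a large number $\Theta$, then a large number $R$ depending on $\Theta$, and finally let $j\to\infty$. The symbols $o$ and $O$ refer to this last limit. We work in
\[
\mathcal R=\{x\in\bar\Omega_t,\ r<1,\ -\Theta<t\leq-1\},\qquad r:=\frac{|z|}R+\frac v{R^2}.
\]
Since $-2\sqrt{d\Theta}\leq v\leq0$, we have $rR\leq|z|\leq2R$ in $\bar{\mathcal R}$. The proof has five steps.

\medskip
Step 1. We construct a barrier $\Psi$. Choose $\epsilon>0$ and $b>0$ such that
\[
\beta(w)-\epsilon\int_{\partial\Sigma}S^3\rho=4b\int_\Sigma S^2\rho .
\]
This is the solvability condition for the Neumann problem
\[
-\frac{\dv(S^2\rho D\chi)}{S^2\rho}+1+\frac{y\cdot DS}S=4b\ \text{ in }\Sigma,\qquad\chi_\nu=(1+\epsilon)S\ \text{ on }\partial\Sigma .
\]
Extend a solution $\chi$ smoothly beyond $\bar\Sigma$. On the cylinder, by homogeneity, $2|t|S_t/S=1+y\cdot DS/S$ with $y=x'/\sqrt{|t|}$. Let $C_2$ be the maximum of this function. Define
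\begin{multline*}
\Psi=M_j+C_3+\chi\Big(\frac{x'}{\sqrt{|t|}}\Big)+b\log\frac{|t|}\Theta\\
+(2C_2+5)\frac{t+\Theta}\Theta+\frac{\big(|z|^2+(2d+4)(t+\Theta)\big)^2}{\Theta^2}.
\end{multline*}
The operator $L$ applied to the last term gives at least $4|z|^2/\Theta^2$, and $D_zS=o(1)$. Hence
\begin{equation}\label{psi}
\cL\Psi+\frac{2S_t}S\geq\frac{3b}{|t|}+\frac{2C_2+5}\Theta+\frac{4|z|^2}{\Theta^2}-o(1),\qquad\Psi_\nu=(1+\epsilon)S+o(1).
\end{equation}
By Lemma \ref{rough} and $|z|^2/\Theta\leq1+|z|^4/\Theta^2$, we can fix $C_3$ so that $F<\Psi$ at $t=-\Theta$. For large $R$ the quartic term also gives $F<\Psi$ on $\{r=1\}$.

On the set in the statement of the lemma, $\Psi\leq M_j+C_4-b\log\Theta$. We choose $\Theta$ with $b\log\Theta\geq C_4+K$. It then suffices to prove that $F<\Psi$ in $\mathcal R$.

\medskip
Step 2. We construct a weight $\omega$. Let $\psi$ be smooth and nondecreasing on $(-\infty,1)$, with $\psi=0$ on $(-\infty,\frac12]$ and $\psi(r)=25(1-r)^{-2}$ near $r=1$. Put
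\[
\omega=\omega_0+\omega_1+\omega_2,\qquad\omega_0=\frac b{|t|}\Big(1+\frac{\epsilon_0v}{\sqrt{|t|}}\Big),\qquad\omega_1=\frac1{t+\Theta},\qquad\omega_2=\frac{\psi(r)}{R^2}.
\]
For small $\epsilon_0>0$, depending only on $w$ and $d$, we have $b/(2|t|)\leq\omega_0\leq b/|t|$ and $\cL\omega_0\geq b/(2t^2)$. Also $\cL\omega_1=-\omega_1^2$. Where $r\geq\frac12$ we have $|Dr|\leq2/R$ and $|\cL r|\leq C_5/R^2$, so
\[
\cL\omega_2\geq-R^{-4}(C_5\psi'+4|\psi''|)\geq-\omega_2^2-C_6R^{-4}.
\]
On the free boundary, $\partial_\nu r=R^{-2}+o(1)>0$ where $r\geq\frac12$. Thus, for large $R$ and $j$,
\begin{equation}\label{om}
\cL\omega+\omega^2\geq0,\qquad\omega_\nu\geq\epsilon_0b\,\Theta^{-3/2}.
\end{equation}

Let $s=1$ at the points where $r\leq\frac12$ and $|t|\leq\Theta/2$, and let $s=0$ elsewhere. Where $s=1$ we have $2\omega\leq2b/|t|+4/\Theta$. Where $s=0$ we have $C_2/|t|\leq2C_2/\Theta+4|z|^2/\Theta^2$, provided $R^2\geq C_2\Theta^2$. In both cases \eqref{psi} gives
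\begin{equation}\label{gain}
\cL\Psi+2s\Big(\frac{S_t}S-\omega\Big)\geq\frac1\Theta-o(1).
\end{equation}

\medskip
Step 3. Let $f=1/\Psi$, so that $f=o(1)$ and $\nabla f=O(f^2)$. Consider the form
\[
Q(\eta,\eta)=\cA(\eta,\eta)+S\omega\sigma^2-Sf|\xi|^2,\qquad\eta=(\xi,\sigma).
\]
We claim that $Q>0$ in $\mathcal R$ for large $j$. Taking $\sigma=0$ then gives $F<\Psi$.

Near $\{t=-\Theta\}\cup\{r=1\}$ we have $Q>0$, because $F<\Psi$ on this set and $\omega$ tends to infinity there. If the claim fails along a subsequence, then $Q$ has a null vector $\eta$ for the first time at some point of $\mathcal R$. On the cylinder at $t=-1$, \eqref{pid} gives
\[
\cA(\eta,\eta)=A\big(\xi'+\tfrac\sigma2y,\ \xi'+\tfrac\sigma2y\big)+\tfrac12S\sigma^2,
\]
which is positive definite in $(\xi',\sigma)$. By homogeneity the same is true at other times. Since $\cA(\eta,\eta)\leq Sf|\xi|^2$, we may normalize $|\xi|=1$, and then $\xi'=o(1)$ and $\sigma=o(1)$. Consequently, each derivative of $v$ which includes a differentiation along $\xi$ or $\eta$ is $o(1)$ at this point. The equation $Q\eta=0$ reads
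\begin{equation}\label{null}
\cA(\eta,e_k)=Sf\xi_k,\qquad\cA(\eta,e_t)=-S\omega\sigma .
\end{equation}

\medskip
Step 4. Suppose that the point is interior. Since $-\cL f=f^2\cL\Psi+2f^3|D\Psi|^2$,
\[
LQ(\eta,\eta)\geq S\sigma^2\cL\omega+Sf^2\cL\Psi .
\]
We apply \eqref{tmp} with $\Gamma_k=-sf\xi_ke_t+\omega\sigma e_k$. By \eqref{null},
\[
\sum_k\partial_kQ(\eta,e_k)=\nabla_\eta S-(Sf)_\xi=-S\omega\sigma+o(f).
\]
If $s=1$, then $\omega$ and its derivatives are bounded and $(S\omega)_\xi=o(1)$. In that case
\begin{align*}
\partial_\xi Q(\eta,e_t)&=\partial_t\cA(\eta,\eta)-\sigma\,\partial_t\cA(\eta,e_t)+\sigma(S\omega)_\xi\\
&=-\delta+\partial_t(Sf)-\sigma^2\partial_t(S\omega)+o(|\sigma|)\\
&=-\delta+fS_t+O(f^2)+o(|\sigma|).
\end{align*}
Finally, $Q(\xi,e_t)=S_\xi=o(1)$, so
\[
\sum_kQ(\Gamma_k,\Gamma_k)\leq sf^2(S_t+S\omega)+S\omega^2\sigma^2+o(f\omega|\sigma|).
\]
As $\omega$ is bounded below, the right side of \eqref{tmp} is at most
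\[
4sf\delta-2sf^2(S_t-S\omega)-2S\omega^2\sigma^2+o(f\omega|\sigma|)+o(f^2).
\]
We have $4f\leq1$ and $o(f\omega|\sigma|)\leq S\omega^2\sigma^2+o(f^2)$. Dividing \eqref{tmp} by $S$, we arrive at
\[
\sigma^2(\cL\omega+\omega^2)+f^2\Big[\cL\Psi+2s\Big(\frac{S_t}S-\omega\Big)-o(1)\Big]\leq0 .
\]
This contradicts \eqref{om} and \eqref{gain}.

\medskip
Step 5. Suppose that the point is on the free boundary. Write $\eta=\eta^\top+\mu\nu$ with $\mu=\nabla_\eta v=\xi\cdot\nu+\sigma S$, so that $\nabla_{\eta^\top}v=0$. By \eqref{b1} and \eqref{null}, $a\mu=Sf\,\xi\cdot\nu$. Thus $(a-Sf)\mu=-S^2f\sigma$. Since $a$ is bounded below, $\mu=O(f|\sigma|)$. Moreover,
\[
\cA(\eta^\top,\eta^\top)=\cA(\eta,\eta)-a\mu^2,\qquad\cA(\eta^\top,e_k)=Sf\big(\xi_k-(\xi\cdot\nu)\nu_k\big).
\]
The third derivative $\partial_\nu\cA(\nu,\eta)$ is $o(1)$. Hence \eqref{b2} gives
\[
\partial_\nu\cA(\eta,\eta)=\partial_\nu\cA(\eta^\top,\eta^\top)+o(|\mu|)\geq a\cA(\eta,\eta)-S^2f^2-o(f|\sigma|).
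\]
Using $S_\nu=aS$ and $Q(\eta,\eta)=0$, we obtain
\[
\partial_\nu Q(\eta,\eta)\geq S\omega_\nu\sigma^2+Sf^2(\Psi_\nu-S)-o(f|\sigma|).
\]
By \eqref{psi} and \eqref{om}, this is positive for large $j$, which is impossible. The claim of Step 3 is proved, and with it the lemma.
\end{proof}

\section{Proof of Theorems \ref{three} and \ref{higher}}

We first determine the sign of $\beta$.

\begin{lem}\label{sign}
Let $w$ be a compact profile in $\RR^m$. If $m\leq2$, or if $w$ is radially symmetric, then $\beta(w)>0$.
\end{lem}

\begin{proof}
By \eqref{pid}, $y\cdot\nu=2S$ on $\partial\Sigma$. The divergence theorem for the field $\frac12S^2\rho\,y$ turns \eqref{beta} into
\begin{equation}\label{beta2}
\beta(w)=\int_\Sigma\Big(1-\frac m2+\frac{|y|^2}4\Big)S^2\rho .
\end{equation}
This is positive for $m\leq2$.

If $w$ is radial, then $Ay=Sy+(m-1)Dw$, that is, $2DS-Sy=(m-1)Dw$. Multiplying by $2DS+Sy$ gives
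\[
4|DS|^2-|y|^2S^2=(m-1)Dw\cdot(2DS+Sy).
\]
Now $2\int Dw\cdot DS\,\rho=-2\int w\,\Delta_\rho S\,\rho=-\int wS\rho$, and $y\cdot Dw=w-2S$. So the integral of the right side against $\rho$ is $-2(m-1)\int S^2\rho$. Inserting this in \eqref{beta2}, we find
\[
\beta(w)=\int_\Sigma\Big(|DS|^2+\frac12S^2\Big)\rho>0.\qedhere
\]
\end{proof}

\begin{lem}\label{nocyl}
Suppose that every cylinder which occurs as a blow-up has $\beta(w)>0$. Then no blow-up is a cylinder.
\end{lem}

\begin{proof}
Along a sequence converging to a cylinder, $F\to\infty$ uniformly near $(0,-1)$, so $J$ is unbounded. It therefore suffices to show that $J$ is bounded.

Suppose not. Choose $t_j\to0$ with $e^{M_j}:=J(t_j)=\max_{t\leq t_j}J\to\infty$, and let $\lambda_j=\sqrt{|t_j|}$. Then \eqref{past} holds, with equality at $t=-1$. Pass to a blow-up by Lemma \ref{blow}. If $m=d$, then by convexity the convergence is global, so $J_j(-1)$ is bounded. This is false, so the limit is a cylinder and Lemma \ref{improve} applies.

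The coefficient in \eqref{dini} is at most $-1$ where $|x|^2\geq(4d+8)|t|$. Hence, for $-2\leq t\leq-1$ and large $j$,
\[
|t|\,D^+J_j\leq-J_j+C(d)\,e^{M_j-K}.
\]
Take $K$ with $C(d)e^{-K}\leq\frac12$. Since $J_j(-1)=e^{M_j}$, the function $J_j$ is strictly decreasing just before $t=-1$. This contradicts \eqref{past}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{three} and \ref{higher}]
If $d=3$, every cylinder has $m\leq2$. If $d\geq4$, we assume that the exceptional case in Theorem \ref{higher} does not occur. This is automatic for axially symmetric data. Indeed, then $x_0$ lies on the axis, and the subspace along which a blow-up is constant is invariant under $O(d-1)$. So the profile of a cylinder is radial or has $m=1$.

By Lemmas \ref{sign} and \ref{nocyl}, every blow-up is given by a compact profile in $\RR^d$. Hence the trajectory $\tilde U(\cdot,\tau)$ is precompact in $C^\infty(\bar B_1)$. Its limit points are strictly convex zeros of $\mathcal M$. Let $U_\infty$ be one of them. It remains to prove that $\tilde U\to U_\infty$.

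We use the following form of the \L ojasiewicz-Simon inequality \cite[Theorem 2]{FM}. Let $X\subset Y\subset X^*$ be continuous embeddings of Banach spaces, with $\langle U,U\rangle>0$ for $U\neq0$ in $X$. Let $E$ be a $C^2$ function near $U_\infty\in X$ whose gradient $\mathcal M$ is a real analytic map into $Y$. If $\mathcal M(U_\infty)=0$ and $\mathcal M'(U_\infty):X\to Y$ is Fredholm of index zero, then for some $\vartheta\in[\frac12,1)$ and all $U$ near $U_\infty$,
\[
|E(U)-E(U_\infty)|^\vartheta\leq C\|\mathcal M(U)\|_Y .
\]
We take the $L^2$ pairing and
\[
X=\{U\in C^{2,\alpha}(\bar B_1):U=p\cdot DU\text{ on }\partial B_1\},\qquad Y=C^\alpha(\bar B_1).
\]
The gradient is given by \eqref{grad}, and it is analytic. Its derivative at $U_\infty$ is a uniformly elliptic operator with a linear oblique boundary condition, so it is Fredholm of index zero.

Let $\mathcal E(\tau)=E(\tilde U)-E(U_\infty)$, which decreases to zero. If it vanishes at a finite time, then $\tilde U$ is stationary from that time on, and we are done. Otherwise, note that all derivatives of $\tilde U$ are bounded. Interpolation gives $\|\mathcal M(\tilde U)\|_Y\leq C_\epsilon\|\tilde U_\tau\|_{L^2}^{1-\epsilon}$ for every $\epsilon>0$. After increasing $\vartheta<1$ slightly, we have $\mathcal E^\vartheta\leq C\|\tilde U_\tau\|_{L^2}$ while $\tilde U$ is near $U_\infty$. By \eqref{weiss}, $-\mathcal E'\geq c\|\tilde U_\tau\|^2_{L^2}$. Therefore
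\[
\int_{\tau_1}^{\tau_2}\|\tilde U_\tau\|_{L^2}\,d\tau\leq C\,\mathcal E(\tau_1)^{1-\vartheta},
\]
as long as $\tilde U$ stays near $U_\infty$ on $[\tau_1,\tau_2]$.

The $L^2$ and $C^\infty$ topologies agree on the closure of the trajectory. Choosing $\tau_1$ large, with $\tilde U(\cdot,\tau_1)$ close to $U_\infty$, we see that $\tilde U$ never leaves the neighborhood and converges to $U_\infty$ in $C^\infty(\bar B_1)$. Transforming back by Lemma \ref{leg} gives the smooth convergence to a compact profile, and the stated bounds follow from it.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} B. Andrews, Harnack inequalities for evolving hypersurfaces, Math. Z. 217 (1994), 179--197.

\bibitem{CV} L. A. Caffarelli and J. L. V\'azquez, A free-boundary problem for the heat equation arising in flame propagation, Trans. Amer. Math. Soc. 347 (1995), 411--441.

\bibitem{DL} P. Daskalopoulos and K.-A. Lee, Convexity and all-time $C^\infty$-regularity of the interface in flame propagation, Comm. Partial Differential Equations 27 (2002), 1139--1163.

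\bibitem{FM} P. M. N. Feehan and M. Maridakis, \L ojasiewicz--Simon gradient inequalities for analytic and Morse--Bott functions on Banach spaces, J. Reine Angew. Math. 765 (2020), 35--67.

\bibitem{FB} J. Fernandez Bonder, The high activation energy limit of an equidiffusional flame model: rate of convergence and a convergent front-following scheme, arXiv:2611.38249.

\bibitem{FK} S. Filippas and R. V. Kohn, Refined asymptotics for the blowup of $u_t-\Delta u=u^p$, Comm. Pure Appl. Math. 45 (1992), 821--869.

\bibitem{GHV} V. A. Galaktionov, J. Hulshof and J. L. V\'azquez, Extinction and focusing behaviour of spherical and annular flames described by a free boundary problem, J. Math. Pures Appl. 76 (1997), 563--608.

\bibitem{Ha} R. S. Hamilton, Harnack estimate for the mean curvature flow, J. Differential Geom. 41 (1995), 215--226.

\bibitem{Hu} G. Huisken, Flow by mean curvature of convex surfaces into spheres, J. Differential Geom. 20 (1984), 237--266.

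\bibitem{LY} P. Li and S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, Acta Math. 156 (1986), 153--201.

\bibitem{Li} G. M. Lieberman, Second Order Parabolic Differential Equations, World Scientific, 1996.

\bibitem{LMZ} H. Liu, S. Munoz and Z. Zhao, Singularity formation and self-shrinkers for the parabolic Bernoulli problem, arXiv:2608.22574.

\bibitem{Lu} A. Lunardi, Analytic Semigroups and Optimal Regularity in Parabolic Problems, Birkh\"auser, 1995.

\bibitem{P} A. Petrosyan, On existence and uniqueness in a free boundary problem from combustion, Comm. Partial Differential Equations 27 (2002), 763--789.

\bibitem{Si} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, Ann. of Math. 118 (1983), 525--571.

\bibitem{Tso} K. Tso, Deforming a hypersurface by its Gauss-Kronecker curvature, Comm. Pure Appl. Math. 38 (1985), 867--882.

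\bibitem{WW} B. Wang and Z. Wang, A Serrin-type over-determined problem for Hessian equations in the exterior domain, arXiv preprint, December 2024.

\bibitem{We} G. S. Weiss, A singular limit arising in combustion theory: fine properties of the free boundary, Calc. Var. Partial Differential Equations 17 (2003), 311--340.

\end{thebibliography}

\end{document}
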